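\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{A power law for the Favard length of all homogeneous self-similar sets}
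\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Favard length of the $n$-th approximation of a homogeneous self-similar set of dimension one decays like a power of $n$. We assume only the open set condition and that the set is not contained in a hyperplane. In almost every direction, the length of the projection is at most $n^{-1/2+o(1)}$. For the Favard length itself we obtain $n^{-1/4+o(1)}$ for the four-corner set and $n^{-1/2+o(1)}$ for the one-dimensional Sierpi\'nski gasket. The proof combines a first passage argument from the theory of directed polymers with a small modification of the digits at widely separated scales.
\end{abstract}

\maketitle

\section{Buffon's needle and self-similar sets}

\subsection{Overview}

The \emph{Favard length} of a planar set is the average length of its orthogonal projections. Up to normalization, it is the probability that a random line meets the set. By a theorem of Besicovitch \cite{B39}, it vanishes for every purely unrectifiable set of finite length. The standard examples are self-similar Cantor sets of dimension one, and \emph{Buffon's needle problem} asks how fast the Favard length of their $n$-th approximation tends to zero.

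\smallskip The decay cannot be faster than $1/n$, and one expects a negative power of $n$. This has been confirmed for the four-corner set and for several other families. Each of these proofs needs precise information about the zeros of a trigonometric polynomial associated with the set. Without such information, the best bound known to us is $e^{-c\sqrt{\log n}}$, which is weaker than every power. Whether a power law holds in general is a central question in the survey \cite{L15}.

\smallskip Theorem~\ref{thm:main} below answers this question for all systems of similarities with a common linear part, with no arithmetic assumption. It also improves the exponents for the two best known examples. Our starting point is that the projections of the natural measure define a martingale with the kind of product structure used by Junk \cite{J22} for directed polymers.

\subsection{Definition}

Let $d,L\geq2$ be integers, let $O$ be an orthogonal $d\times d$ matrix and let $z_1,\dots,z_L\in\R^d$. The maps
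\begin{align*}
f_i(x)\coloneqq L^{-1}Ox+z_i,\qquad i=1,\dots,L,
\end{align*}
determine a unique non-empty compact set $K=\bigcup_if_i(K)$. We call $K$ a \emph{homogeneous self-similar set} with \emph{digits} $z_1,\dots,z_L$. We work under the following two assumptions:
\begin{align}
&\text{there is a bounded open $U\neq\emptyset$ such that $f_1(U),\dots,f_L(U)$ are disjoint subsets of $U$,}\tag{OSC}\label{eq:osc}\\
&\text{$K$ is not contained in an affine hyperplane.}\tag{Span}\label{eq:span}
\end{align}
The first is the \emph{open set condition}, under which $K$ has positive and finite one-dimensional Hausdorff measure. The \emph{four-corner set} corresponds to $d=2$, $L=4$, $O=\mathrm{Id}$ and the digits $\{0,\frac34\}^2$. The \emph{one-dimensional Sierpi\'nski gasket} corresponds to $d=2$, $L=3$, $O=\mathrm{Id}$ and the vertices of an equilateral triangle.

\smallskip Let $K_n$ be the closed $L^{-n}$-neighborhood of $K$. Write $\sigma$ for the uniform probability measure on the unit sphere $S^{d-1}$, and $\pi_t(x)\coloneqq t\cdot x$ for $t\in S^{d-1}$. With $|\cdot|$ denoting Lebesgue measure on $\R$, the Favard length of $K_n$ is
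\begin{align*}
\Fav(K_n)\coloneqq\int_{S^{d-1}}|\pi_tK_n|\,\sigma(\mathrm dt).
\end{align*}

\subsection{Known results}

We recall the results closest to ours, for $d=2$ and $O=\mathrm{Id}$ unless stated otherwise. More background can be found in \cite{L15}.

\smallskip Mattila \cite{M90} proved that $\Fav(K_n)\geq c/n$, and Bateman and Volberg \cite{BaV10} improved this to $c\log n/n$ for the four-corner set. The first upper bound, due to Peres and Solomyak \cite{PS02}, is $Ce^{-c\log^*n}$, where $\log^*n$ is the number of logarithms needed to bring $n$ below one.

\smallskip The first power law was obtained by Nazarov, Peres and Volberg \cite{NPV10}, who showed that $\Fav(K_n)\leq n^{-1/6+o(1)}$ for the four-corner set. As far as we know, the best exponent for this set so far is $1/5$, see \cite{M25}. Their method gives power laws for the gasket \cite{BV10}, for $L=4$ \cite{BLV14}, and for product sets with a tiling direction \cite{LZ10}. For products of two sets of rational digits, bounds of order $n^{-c}$ or $n^{-c/\log\log n}$ are known under restrictions on the number of digits or on the cyclotomic divisors of their generating polynomials \cite{BLV14,LM22}. The paper \cite{M25} also treats rational product sets in $\R^d$.

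\smallskip For arbitrary digits, Bond and Volberg \cite{BV12} proved that $\Fav(K_n)\leq Ce^{-c\sqrt{\log n}}$. Slower rates are available for much larger classes of sets, including those with rotations, see for example \cite{D24}.

\subsection{Polynomial decay of the projections}

Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:osc} and \eqref{eq:span}. There exists $\gamma\in(0,\frac12]$ such that the following hold for every $\eps>0$.
\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item There exists $C$ such that, for all $n\geq1$ and $u>0$,
\begin{align}\label{eq:main_tail}
\sigma\big(\{t:|\pi_tK_n|>u\}\big)\leq Cn^\eps(nu^2)^{-\gamma}.
\end{align}
\item There exists $C$ such that, for all $n\geq1$,
\begin{align*}
\Fav(K_n)\leq Cn^{-\gamma+\eps}.
\end{align*}
\item For $\sigma$-almost every $t$, we have $|\pi_tK_n|\leq n^{-1/2+\eps}$ for all large $n$.
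\end{enumerate}
One can take $\gamma=\frac14$ for the four-corner set. One can take $\gamma=\frac12$ if $d=2$, $L=3$ and the digits are not collinear, in particular for the gasket.
\end{theorem}

We deduce this in Section~\ref{sec:proofs} from a statement about more general Cantor sets, which is given in Section~\ref{sec:general}.

\begin{remark}
\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item In the plane, \eqref{eq:span} only excludes subsets of a line. It cannot be dropped, since a segment is a homogeneous self-similar set.
\item The theorem covers all planar product sets of this type, with any number of rational or irrational digits in each factor. There is no loss of a factor $\log\log n$ in the exponent.
\item The exponent in part (iii) does not depend on $K$. The digits only affect our estimate for the size of the exceptional set of directions.
\end{enumerate}
\end{remark}

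\subsection{Extensions and further research}

Theorem~\ref{thm:general} allows a different rotation in each generation, so exact self-similarity is not needed. Two problems are not resolved here.
\begin{itemize}[leftmargin=.8cm]
\item We do not reach the exponent $1$ suggested by the lower bounds. Our argument shows that the second moment of a typical projection grows almost linearly, but does not exclude that this growth comes from rare, very large values.
\item If the maps have different linear parts, then the Fourier transform of the natural measure is no longer a product, and the proof of Theorem~\ref{thm:general}(iii) does not apply.
\end{itemize}

\section{Projections of measures with product structure}\label{sec:general}

\subsection{Background}

Fix a direction and let $M_N$ be the density, at resolution $L^{-N}$, of the projection of the natural measure on $K$. Then $(M_N)_{N\geq0}$ is a non-negative martingale. Following the general plan of \cite{NPV10}, we prove that
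\begin{enumerate}
\item[(a)] a large second moment of $M_N$ forces the projections to be small, and
\item[(b)] the second moment is large in most directions.
\end{enumerate}

\smallskip For (a), we use the argument of \cite[Theorem 2.1(ii) and (iii)]{J22}. It concerns a martingale that grows by at most a constant factor per step and whose continuation after any time is dominated, in the convex order, by a fresh copy. Splitting at the first time $\tau$ at which the martingale exceeds $T$ gives
\begin{align*}
\E[M_N^2]\leq T+CT^2\,\P(\tau\leq N)\,\E[M_N^2].
\end{align*}
So $\E[M_N^2]>2T$ implies $\P(\tau\leq N)\geq cT^{-2}$. In our setting, $\tau$ is the first generation in which more than $T$ cylinders lie over a given interval, and the continuation is a sum of translated copies. Such stacks then contain a fraction $c/T$ of all cylinders, and $O(T\log T)$ repetitions capture almost everything. A related stopping argument, with weaker exponents, appears in \cite{NPV10}; see also \cite{M25}. The threshold $T^{-2}$ is responsible for the exponent $\frac12$ in Theorem~\ref{thm:main}.

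\smallskip For (b), the earlier papers remove a block of consecutive factors from the Fourier transform of the measure. They bound the integral of the remaining product from below by positive definiteness, a device known as Salem's trick, and then put the factors back. The last step is the difficult one, because many consecutive factors can be small at the same frequency.

\smallskip We keep Salem's trick but change the factors only slightly, and only at widely separated scales. At each of these scales, the digit is omitted with a small probability. Because of the separation, the cost of undoing the changes splits into a product once we average over the direction. It is then enough to know that a \emph{single} factor is rarely small, and this holds for every digit set.

\subsection{Second moments and small projections}

Let $d\geq2$ and let $\cZ\subset B(0,\frac1{20})$ be a set of $L$ points whose affine hull is $\R^d$. Let $(O_j)_{j\geq0}$ be orthogonal matrices. Put
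\begin{align*}
K\coloneqq\Big\{\sum_{j\geq0}L^{-j}O_jv_j:v_j\in\cZ\Big\}\subset B(0,\tfrac1{10}),
\end{align*}
and let $\mu$ be the law of the series when the $v_j$ are independent and uniform in $\cZ$. A superscript $(a)$ indicates that an object is defined from the shifted sequence $(O_{a+j})_{j\geq0}$.

\smallskip For $v\in\cZ^n$, let $x_v\coloneqq\sum_{j<n}L^{-j}O_jv_j$. The \emph{cylinder} $K[v]$ and the measure $\mu[v]$ are the images of $K^{(n)}$ and $\mu^{(n)}$ under $x\mapsto x_v+L^{-n}x$. The product structure we use is
\begin{align}\label{eq:product}
K=\bigcup_{v\in\cZ^n}K[v],\qquad\mu=L^{-n}\sum_{v\in\cZ^n}\mu[v].
\end{align}
We assume that there exists $C_0$ such that
\begin{align}\tag{Sep}\label{eq:sep}
\#\big\{v\in\cZ^n:|x_v^{(a)}-y|\leq L^{-n}\big\}\leq C_0\qquad\text{for all }a,n\geq0\text{ and }y\in\R^d.
\end{align}

Let $\cD_n$ be the partition of $\R$ into the intervals $[iL^{-n},(i+1)L^{-n})$, $i\in\Z$, and let $D_n(x)$ be the interval containing $x$. For a direction $t$, which we suppress from the notation, define
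\begin{align*}
M_n(x)\coloneqq L^n(\pi_t\mu)(D_n(x)),\qquad p_n\coloneqq|\pi_tK_n|.
\end{align*}
The sequence $p_n$ is non-increasing and bounded by $3$. By \eqref{eq:product},
\begin{align}\label{eq:trivial}
p_{a+n}\leq p_n^{(a)}.
\end{align}

On the Fourier side, for $\xi\in\R^d$ and a finite set $J$ of non-negative integers, put
\begin{align*}
w(\xi)\coloneqq\Big|\frac1L\sum_{z\in\cZ}e^{2\pi iz\cdot\xi}\Big|^2,\qquad w_j(\xi)\coloneqq w(L^{-j}O_j^{\mathsf T}\xi),\qquad W_J\coloneqq\prod_{j\in J}w_j,
\end{align*}
so that $|\widehat\mu|^2=\prod_{j\geq0}w_j$. Intervals of indices such as $[a,b)$ consist of integers. Let $\cQ_a$ be the partition of $\R^d$ into the cubes $L^a(y+[0,1)^d)$, $y\in\Z^d$. For $F\geq0$ and $0\leq a\leq b$, we use the local average
\begin{align*}
\|F\|_{a,b}\coloneqq\sup_{Q\in\cQ_b}\ L^{-d(b-a)}\sum_{Q'\in\cQ_a,\ Q'\subset Q}\ \sup_{Q'}F.
\end{align*}
It is monotone and subadditive in $F$. Grouping the cubes of $\cQ_a$ according to their ancestor in $\cQ_b$ shows that
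\begin{align}\label{eq:submult}
\|FF'\|_{a,c}\leq\|F\|_{a,b}\,\|F'\|_{b,c}\qquad\text{for }a\leq b\leq c.
\end{align}
At the beginning of Section~\ref{sec:proofs} we check that \eqref{eq:sep} implies
\begin{align}\label{eq:mean}
\|W_J\|_{a,b}\leq CL^{-|J|}\qquad\text{for all }J\subset[a,b).
\end{align}
We say that \emph{non-concentration} holds with exponent $\gamma\in(0,1]$ if there exists $C$ such that
\begin{align}\tag{NC}\label{eq:nc}
\big\|\ind_{\{w_b\leq\lambda\}}W_{[a,b)}\big\|_{a,b}\leq C\lambda^\gamma L^{-(b-a)}\qquad\text{for all }0\leq a\leq b\text{ and }L^{-(b-a)}\leq\lambda\leq1.
\end{align}
Both \eqref{eq:sep} and \eqref{eq:nc} are inherited, with the same constants, by the shifted sequences.

\begin{theorem}\label{thm:general}
Assume \eqref{eq:sep}.
\begin{enumerate}[leftmargin=.8cm,label=(\roman*)]
\item Let $T\geq1$ and $N\geq1$. In every direction in which $\|M_N\|_2^2>2T$, we have, for all $n\geq0$,
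\begin{align*}
\Big(p_{N+n}-\frac5T\Big)_+\leq\Big(1-\frac1{72L^2T}\Big)\Big(p_n^{(N)}-\frac5T\Big)_+.
\end{align*}
\item There exists $\gamma>0$ such that \eqref{eq:nc} holds.
\item If \eqref{eq:nc} holds with exponent $\gamma$, then for every $\eps>0$ there exists $C$ such that, for all $T,N\geq1$,
\begin{align*}
\sigma\big(\|M_N\|_2^2\leq T\big)\leq CN^\eps(T/N)^\gamma.
\end{align*}
\item If \eqref{eq:nc} holds with exponent $\gamma$, then for every $\eps>0$ there exists $C$ such that, for all $n\geq1$ and $u>0$,
\begin{align*}
\sigma(p_n>u)\leq Cn^\eps(nu^2)^{-\gamma}.
\end{align*}
\end{enumerate}
\end{theorem}

The next two examples compute the exponent in the classical cases. They use the following consequence of \eqref{eq:submult} and \eqref{eq:mean}: for $E\subset\R^d$ and $0\leq\ell\leq b-a$,
\begin{align}\label{eq:cut}
\|\ind_EW_{[a,b)}\|_{a,b}\leq CL^{-(b-a-\ell)}\|\ind_EW_{[b-\ell,b)}\|_{b-\ell,b}.
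\end{align}

\begin{example}\label{ex:three}
Let $d=2$ and $L=3$. After an invertible linear change of variables, $w$ becomes
\[
\tfrac19\big|1+e^{2\pi iy_1}+e^{2\pi iy_2}\big|^2.
\]
Its zeros are the points of $\pm(\frac13,\frac23)+\Z^2$, and at these points the sum has an invertible differential as a map from $\R^2$ to $\mathbb C$. Hence $w$ is at least a constant times the squared distance to its zero set.

Let $\ell\coloneqq\lfloor\frac12\log_3(1/\lambda)\rfloor$. Within each square of $\cQ_b$, the set $E=\{w_b\leq\lambda\}$ meets a bounded number of squares of $\cQ_{b-\ell}$. The last norm in \eqref{eq:cut} is therefore at most $C3^{-2\ell}$, and \eqref{eq:nc} holds with $\gamma=\frac12$.
\end{example}

\begin{example}\label{ex:four}
Let $\cZ=\{0,\frac1{40}\}^2$ and $O_j=\mathrm{Id}$. Then $w_j(\xi)=\varphi_j(\xi_1)\varphi_j(\xi_2)$ with $\varphi_j(y)\coloneqq\cos^2(\pi4^{-j}y/40)$. For product functions, $\|\cdot\|_{a,b}$ is the product of the analogous one-dimensional quantities. Thus \eqref{eq:mean} gives $\|\prod_{j\in[a,b)}\varphi_j\|_{a,b}\leq C2^{-(b-a)}$.

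Let $\lambda\leq\rho\leq1$ and $\ell\coloneqq\lfloor\frac12\log_4(1/\rho)\rfloor$. Within an interval of length $4^b$, the set $\{\varphi_b\leq\rho\}$ is covered by a bounded number of intervals of length $4^{b-\ell}$. Arguing as in \eqref{eq:cut},
\begin{align*}
\Big\|\ind_{\{\varphi_b\leq\rho\}}\prod_{j\in[a,b)}\varphi_j\Big\|_{a,b}\leq C2^{-(b-a-\ell)}4^{-\ell}\leq C\rho^{1/4}2^{-(b-a)}.
\end{align*}
The set $\{w_b\leq\lambda\}$ is covered by $O(\log(2/\lambda))$ sets $\{\varphi_b\leq\rho_1\}\times\{\varphi_b\leq\rho_2\}$ with $\rho_1,\rho_2\in[\lambda,1]$ and $\rho_1\rho_2\leq2\lambda$. So \eqref{eq:nc} holds for every $\gamma<\frac14$.
\end{example}

\section{Proofs}\label{sec:proofs}

The constants $c,C>0$ may change from line to line. They depend only on $\cZ$, on the constants in \eqref{eq:sep} and \eqref{eq:nc}, and on the exponents that have been fixed. In particular, they are the same for all directions and all shifted sequences.

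\begin{proof}[Proof of \eqref{eq:mean}]
By rescaling and shifting, we can assume $a=0$. We have $W_J=|\widehat\nu|^2$, where $\nu$ is the law of $\sum_{j\in J}L^{-j}O_jv_j$. Fixing the digits outside $J$ and using \eqref{eq:sep}, we see that every ball of radius $L^{-b}$ has $\nu$-measure at most $C_0L^{-|J|}$.

Choose an integrable function $\chi\geq\ind_{[-1,1]^d}$ whose Fourier transform is supported in the unit ball. For every $y\in\R^d$,
\begin{align}\label{eq:majorant}
L^{-db}\int_{y+[0,L^b)^d}W_J\leq L^{-db}\int\chi\big(L^{-b}(\xi-y)\big)W_J(\xi)\dd\xi\leq C(\nu\otimes\nu)\big(|x-x'|\leq L^{-b}\big)\leq CL^{-|J|}.
\end{align}
Since $\nu$ is supported in the unit ball, there is a fixed Schwartz function $\psi$ with $\widehat\nu=\widehat\nu*\psi$. The Cauchy--Schwarz inequality gives $W_J\leq CW_J*|\psi|$. The function $\Psi(\xi)\coloneqq\sup_{|h|\leq\sqrt d}|\psi(\xi+h)|$ is integrable, and
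\begin{align*}
\sup_{Q'}W_J\leq C\int_{Q'}W_J*\Psi\qquad\text{for all }Q'\in\cQ_0.
\end{align*}
Summing over the $Q'$ in a cube of $\cQ_b$ and applying \eqref{eq:majorant} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\textbf{Part (i)}: For $D\in\cD_k$, define the height of the stack over $D$ by
\begin{align*}
S(D)\coloneqq\#\big\{v\in\cZ^k:\pi_tK[v]\cap D\neq\emptyset\big\}.
\end{align*}
We have $M_k\leq S(D)$ on $D$. Moreover, $S\leq1$ on $\cD_0$, and $S(D')\leq LS(D)$ if $D'$ is a child of $D$. Let $\cS$ be the family of maximal intervals in $\cD_0\cup\dots\cup\cD_N$ with $S(D)>T$. These intervals are disjoint, have generation at least one and satisfy $S(D)\leq LT$. Outside their union, $M_N\leq T$.

Let $D\in\cS\cap\cD_k$. By \eqref{eq:product}, the restriction of $M_N$ to $D$ is a sum of $S(D)$ functions of the form
\begin{align*}
M_{N,v}(x)\coloneqq L^{N-k}(\pi_t\mu[v])(D_N(x)),\qquad v\in\cZ^k.
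\end{align*}
The measure $\pi_t\mu[v]$ is a rescaled translate of $\pi_t\mu^{(k)}$. Each interval of $\cD_{N-k}$ meets at most two intervals of a translated copy of this partition, and conversely. Therefore $\|M_{N,v}\|_2^2\leq4|D|\,\|M^{(k)}_{N-k}\|_2^2$, and by convexity
\begin{align}\label{eq:restart}
\int_DM_N^2\leq4S(D)^2|D|\,\|M^{(k)}_{N-k}\|_2^2\leq4L^2T^2|D|\,\|M^{(k)}_{N-k}\|_2^2.
\end{align}

For $0\leq a\leq N$, put $E_a\coloneqq\|M^{(a)}_{N-a}\|_2^2$. Let $\cS_a$ be the family defined as above for the sequence shifted by $a$, with $N-a$ in place of $N$, and let $q_a$ be its total length. Since the densities have integral one, \eqref{eq:restart} gives
\begin{align*}
E_N\leq1,\qquad E_a\leq T+4L^2T^2q_a\max_{a<a'\leq N}E_{a'}\quad\text{for }a<N.
\end{align*}
If $q_a\leq(8L^2T^2)^{-1}$ for all $a<N$, then downward induction yields $E_0\leq2T$, contrary to our assumption. We can therefore fix $a<N$ with $q_a>(8L^2T^2)^{-1}$.

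From now on we work with the sequence shifted by $a$. Write $jD$ for the interval concentric with $D$ and $j$ times as long. By the Vitali covering lemma, there is a subfamily $\cS'\subset\cS_a$ of total length at least $q_a/9$ such that the intervals $3D$, $D\in\cS'$, are disjoint.

Call a word of length $N-a$ \emph{captured} by $D\in\cS'$ if one of its prefixes is counted by $S(D)$. The projection of its cylinder then lies in $3D$, so no word is captured twice. The proportion of captured words is thus
\begin{align*}
A\coloneqq\sum_{D\in\cS'}S(D)|D|\geq T\sum_{D\in\cS'}|D|\geq\frac1{72L^2T}.
\end{align*}
Consider the $L^{-(N-a+n)}$-neighborhoods of the cylinders of generation $N-a$. Those of the captured words project into $\bigcup_{D\in\cS'}5D$, which has length at most $5A/T$. Each of the others has a projection of length $L^{-(N-a)}p_n^{(N)}$. Together with \eqref{eq:trivial}, this gives
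\begin{align*}
p_{N+n}\leq p^{(a)}_{N-a+n}\leq A\,\frac5T+(1-A)p_n^{(N)}.
\end{align*}
Subtracting $5/T$ from both sides finishes the proof.

\smallskip\textbf{Part (ii)}: We show that $W_{[b-\ell,b)}$ is exponentially small on all but a few cubes, and that $\{w\leq\lambda\}$ is covered about as efficiently as a hypersurface.

\smallskip\emph{Step 1.} There exists $\alpha\in(0,1)$ such that, for all $0\leq\ell\leq b$ and $Q\in\cQ_b$,
\begin{align}\label{eq:few}
\#\Big\{Q'\in\cQ_{b-\ell}:Q'\subset Q,\ \sup_{Q'}W_{[b-\ell,b)}>L^{-\alpha\ell}\Big\}\leq CL^{\ell/2}.
\end{align}
This follows from the counting argument of Erd\H os and Kahane, see \cite{PSS00}, which we repeat. We may assume $\ell\geq1$. Choose a basis of $\R^d$ contained in $\cZ-\cZ$ and let $\cL$ be the dual of the lattice it generates. Then
\begin{align*}
1-w(\xi)=L^{-2}\sum_{z,z'\in\cZ}\big(1-\cos(2\pi(z-z')\cdot\xi)\big)\geq c\dist(\xi,\cL)^2.
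\end{align*}
Fix $\rho>0$ such that distinct points of $\cL$ are more than $2(1+L)\rho$ apart. Let $y_j$ be a point of $L^jO_j\cL$ closest to $\xi$, and call $j$ \emph{resonant} if $|\xi-y_j|\leq\rho L^j$. If $j$ is not resonant, then $w_j(\xi)\leq1-c\rho^2$. So $W_{[b-\ell,b)}(\xi)>L^{-\alpha\ell}$ implies that at most $C\alpha\ell$ indices in $[b-\ell,b)$ are not resonant.

For $\xi\in Q$, the number of possible values of $y_{b-1}$ is bounded. So is the number of possible values of $y_j$ given $y_{j+1}$. If both $j$ and $j+1$ are resonant, then $|y_j-y_{j+1}|\leq(1+L)\rho L^j$, and $y_{j+1}$ determines $y_j$. Finally, $y_{b-\ell}$ confines $\xi$ to a bounded number of cubes of $\cQ_{b-\ell}$. The left-hand side of \eqref{eq:few} is therefore at most
\[
C\sum_{i\leq C\alpha\ell}\binom\ell iC^{2i},
\]
where $C$ does not depend on $\alpha$. This is at most $CL^{\ell/2}$ if $\alpha$ is small enough.

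\smallskip Now suppose that a set $E$ meets at most $CL^{(d-1+\alpha/2)\ell}$ cubes of $\cQ_{b-\ell}$ within each cube of $\cQ_b$. By \eqref{eq:few} and $d\geq2$,
\begin{align*}
\|\ind_EW_{[b-\ell,b)}\|_{b-\ell,b}\leq CL^{-d\ell}\big(L^{\ell/2}+L^{(d-1-\alpha/2)\ell}\big)\leq CL^{-(1+\alpha/2)\ell}.
\end{align*}
If $\ell\leq b-a$, then \eqref{eq:cut} gives
\begin{align}\label{eq:thin}
\|\ind_EW_{[a,b)}\|_{a,b}\leq CL^{-\alpha\ell/2}L^{-(b-a)}.
\end{align}

\smallskip\emph{Step 2.} All translates of $w$ lie in the finite-dimensional space spanned by the functions $e^{2\pi iy\cdot\xi}$, $y\in\cZ-\cZ$, and their coefficient vectors have the same Euclidean norm. An element of this space is determined by its derivatives at the origin up to some fixed order $m\geq1$. Hence there exists $c_1>0$ such that
\begin{align}\label{eq:finite_type}
\max_{|\beta|\leq m}|\partial^\beta w(\xi)|\geq c_1\qquad\text{for all }\xi\in\R^d.
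\end{align}

Put $\tau\coloneqq\alpha/4$ and $\lambda_i\coloneqq\lambda^{\tau^i}$. By \eqref{eq:mean}, it suffices to prove \eqref{eq:nc} for $\lambda$ below a small constant, so we assume $\lambda_m<c_1$. Suppose that $w(\xi)\leq\lambda$. By \eqref{eq:finite_type}, there exists $i<m$ such that all derivatives of order $i$ at $\xi$ are at most $\lambda_i$ in absolute value, while some derivative of order $i+1$ exceeds $\lambda_{i+1}$ in absolute value. Thus $\{w\leq\lambda\}$ is covered by a bounded number of sets
\begin{align*}
E'=\big\{|g|\leq r,\ |\partial_qg|>r^\tau\big\},\qquad\text{where }g=\partial^\beta w,\quad|\beta|=i<m,\quad r=\lambda_i,\quad1\leq q\leq d.
\end{align*}

Let $E''$ be the $L\sqrt d\,r$-neighborhood of $E'$. The first and second derivatives of $g$ are bounded. For small $\lambda$, it follows that $|g|\leq Cr$ and $|\partial_qg|\geq r^\tau/2$ on $E''$. Consider a segment of length $cr^\tau$ that is parallel to the $q$-th axis and meets $E''$. If $c$ is small, then $|\partial_qg|\geq r^\tau/4$ on the whole segment, so its intersection with $E''$ has length at most $Cr^{1-\tau}$. By Fubini's theorem, $E''$ has volume at most $Cr^{1-2\tau}$ in every ball of radius $\sqrt d$.

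Let $\ell\coloneqq\lfloor\log_L(1/r)\rfloor$, so that $r\leq L^{-\ell}<Lr$. We have $\ell\leq b-a$ because $r\geq\lambda\geq L^{-(b-a)}$. Comparing volumes, the set $E\coloneqq L^bO_bE'$ meets at most $Cr^{1-2\tau-d}\leq CL^{(d-1+\alpha/2)\ell}$ cubes of $\cQ_{b-\ell}$ within each cube of $\cQ_b$. These sets $E$ cover $\{w_b\leq\lambda\}$, and $r\leq\lambda_m$. So \eqref{eq:thin} proves \eqref{eq:nc} with $\gamma=\alpha\tau^m/2$.

\smallskip\textbf{Part (iii)}: Put
\begin{align*}
\cI(t)\coloneqq\int_{|r|\leq L^N}|\widehat\mu(rt)|^2\dd r.
\end{align*}
A one-dimensional majorant, as in \eqref{eq:majorant}, gives
\begin{align*}
\cI(t)\leq CL^N(\pi_t\mu\otimes\pi_t\mu)\big(|x-x'|\leq L^{-N}\big)\leq C\|M_N\|_2^2.
\end{align*}
Fix $0<s<s'<\gamma$ and $\eps>0$. Since $s$ can be arbitrarily close to $\gamma$, it suffices to prove that
\begin{align}\label{eq:goal}
\sigma(\cI\leq T)\leq CN^{2\eps}(T/N)^s
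\end{align}
for large $N$ and $1\leq T\leq N$.

The set $\cZ$ has diameter at most $\frac1{10}$, so $w(\xi)\geq1-|\xi|^2/4$. For $|\xi|\leq L^p$, this implies $\prod_{j\geq p}w_j(\xi)\geq\frac23$, and hence
\begin{align}\label{eq:low}
W_{[0,p)}(\xi)\leq\tfrac32|\widehat\mu(\xi)|^2\qquad\text{and}\qquad w_j(\xi)\geq\tfrac34\quad\text{for }j\geq p.
\end{align}

\smallskip\emph{Step 1: the modified product.} Let $\eta\in(0,\frac12]$ be a small constant, to be chosen in Step 2 independently of $T$ and $N$. Put $\theta\coloneqq1+(L-1)\eta$. Let $k$ and $G$ be the smallest integers such that
\begin{align*}
\Lambda\coloneqq\theta^k\geq3T\qquad\text{and}\qquad\lambda\coloneqq L^{-G}\leq\eta/N.
\end{align*}
Then $\Lambda\leq3LT$, and $m\coloneqq k(G+1)$ is at most $C_\eta(\log N)^2$.

Consider a window $[a,b)$ with $a\geq0$ and $b=a+m\leq N$. We modify the factors with index in
\[
I\coloneqq\{a+i(G+1)-1:1\leq i\leq k\}.
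\]
For each $j\in I$, the interval $[j-G,j)$ lies in the window and is disjoint from $I$. Define
\begin{align*}
h_j\coloneqq(1-\eta)w_j+\eta,\qquad H\coloneqq W_{[0,b)\setminus I}\prod_{j\in I}h_j,\qquad\cR\coloneqq\prod_{j\in I}\frac{h_j}{\max(w_j,\lambda)}.
\end{align*}

The function $w_j$ is the characteristic function of $L^{-j}O_j(v_j-v_j')$, where $v_j'$ is an independent copy of $v_j$. This variable vanishes with probability $1/L$. If we replace it by zero with probability $\eta$, the characteristic function becomes $h_j$ and the probability of vanishing becomes $\theta/L$. Therefore $H(\xi)=\E[e^{2\pi iV\cdot\xi}]$ for a random vector $V$ with $\P(V=0)\geq\Lambda L^{-b}$. Since $H\geq0$, for every direction $t$,
\begin{align*}
\int_{|r|\leq L^b}H(rt)\dd r\geq\int\big(1-L^{-b}|r|\big)_+H(rt)\dd r=L^b\,\E\bigg[\Big(\frac{\sin(\pi L^bV\cdot t)}{\pi L^bV\cdot t}\Big)^2\bigg]\geq\Lambda.
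\end{align*}
If $\cI(t)\leq T$, then by $H\leq W_{[0,a)}$ and \eqref{eq:low}, the range $|r|\leq L^a$ contributes at most $\frac32T\leq\Lambda/2$. Thus
\begin{align}\label{eq:salem}
\cI(t)\leq T\quad\Longrightarrow\quad\int_{L^a<|r|\leq L^b}H(rt)\dd r\geq\frac\Lambda2.
\end{align}

\smallskip\emph{Step 2: the average over directions.} We claim that, for a suitable $\eta$,
\begin{align}\label{eq:average}
U_a(t)\coloneqq\int_{L^a<|r|\leq L^b}(H\cR^s)(rt)\dd r\qquad\text{satisfies}\qquad\int U_a\dd\sigma\leq Cm\Lambda^{1+s+\eps}.
\end{align}
The constants in this step do not depend on $\eta$. Write $H\cR^s=W_{[0,b)\setminus I}\prod_{j\in I}g_j$ with $g_j\coloneqq h_j^{1+s}\max(w_j,\lambda)^{-s}$, and put $\eta'\coloneqq(1+s)\eta\leq1$. Then
\begin{align}\label{eq:expand}
g_j\leq(1-\eta')w_j+\eta'+4\eta^{1+s'}F_j,\qquad\text{where }F_j\coloneqq\max(w_j,\lambda)^{-s'}.
\end{align}
Indeed, if $w_j\geq\lambda$, then $g_j=w_j(1+y)^{1+s}$ with $y=\eta(1-w_j)/w_j$, and we use
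\[
(1+y)^{1+s}\leq1+(1+s)y+4y^{1+s'}\qquad\text{for }y\geq0.
\]
If $w_j<\lambda$, then $h_j\leq2\eta$ and $g_j\leq4\eta(\eta/\lambda)^s\leq4\eta(\eta/\lambda)^{s'}$, because $\lambda\leq\eta$.

Next, $F_j\leq\sum_{i=0}^GL^{(i+1)s'}\ind_{\{w_j\leq L^{-i}\}}$. Since $s'<\gamma$, assumption \eqref{eq:nc} gives
\begin{align}\label{eq:block}
\|F_jW_{[j-G,j)}\|_{j-G,j}\leq CL^{-G}\qquad\text{for }j\in I.
\end{align}

Fix an integer $p\in(a,b]$ and set
\[
\Phi_p\coloneqq W_{[0,p)\setminus I}\prod_{j\in I\cap[0,p)}g_j.
\]
Insert \eqref{eq:expand} and expand the product. Each term corresponds to a partition of $I\cap[0,p)$ into sets $I_0$, $I_1$, $I_2$, according to which of the three summands is chosen. It equals
\begin{align*}
(1-\eta')^{|I_0|}(\eta')^{|I_1|}\big(4\eta^{1+s'}\big)^{|I_2|}\ W_{[0,p)\setminus(I_1\cup I_2)}\prod_{j\in I_2}F_j.
\end{align*}
Apply \eqref{eq:submult}, cutting $[0,p]$ at the points $j-G$ and $j$ for $j\in I_2$, and nowhere else. We use \eqref{eq:block} on the pieces $[j-G,j]$ and \eqref{eq:mean} on the remaining $|I_2|+1$ pieces. This gives
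\begin{align*}
\Big\|W_{[0,p)\setminus(I_1\cup I_2)}\prod_{j\in I_2}F_j\Big\|_{0,p}\leq C^{1+|I_2|}L^{-p+|I_1|+|I_2|}.
\end{align*}
It is important that no constant is lost for the indices in $I_0$ and $I_1$. Summing over all partitions, we obtain
\begin{align*}
\|\Phi_p\|_{0,p}\leq CL^{-p}\,\Gamma^{|I\cap[0,p)|},\qquad\text{where }\Gamma\coloneqq1+(1+s)(L-1)\eta+C_1\eta^{1+s'}
\end{align*}
and $C_1$ does not depend on $\eta$. We now fix $\eta$ so small that $C_1\eta^{s'}\leq\eps$. By Bernoulli's inequality, $\Gamma\leq\theta^{1+s+\eps}$.

For $|\xi|\leq L^p$ and $j\in I$ with $j\geq p$, \eqref{eq:low} gives $g_j(\xi)\leq(h_j(\xi)/w_j(\xi))^s\leq1+\eta\leq\Gamma$. Hence $H\cR^s\leq\Gamma^{|I\setminus[0,p)|}\Phi_p$ on this ball, which is covered by $2^d$ cubes of $\cQ_p$ up to a null set. In polar coordinates,
\begin{align*}
\int_{S^{d-1}}\int_{L^{p-1}<|r|\leq L^p}(H\cR^s)(rt)\dd r\,\sigma(\mathrm dt)&\leq CL^{-(d-1)p}\int_{|\xi|\leq L^p}H\cR^s\dd\xi\\
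&\leq CL^p\,\Gamma^{|I\setminus[0,p)|}\|\Phi_p\|_{0,p}\leq C\Gamma^k\leq C\Lambda^{1+s+\eps}.
\end{align*}
Summing over the $m$ values of $p$ proves \eqref{eq:average}.

\smallskip\emph{Step 3: undoing the modification.} Let $N'\coloneqq\lfloor N/m\rfloor$ and $Y\coloneqq N'/4$. For large $N$, we have $1\leq Y\leq\eta/\lambda$.

Every factor of $\cR$ is at least one, and a factor with $w_j\leq\lambda$ is at least $\eta/\lambda$. Wherever $\cR<Y$, it follows that $w_j>\lambda$ for all $j\in I$, and so $H=\cR\,W_{[0,b)}$. By \eqref{eq:low},
\begin{align}\label{eq:undo}
H\leq\tfrac32Y|\widehat\mu|^2+Y^{-s}H\cR^s\qquad\text{on }\{|\xi|\leq L^b\}.
\end{align}

Suppose that $\cI(t)\leq T$ and consider the disjoint windows starting at $a=0,m,\dots,(N'-1)m$. At least half of them satisfy
\begin{align*}
\int_{L^a<|r|\leq L^{a+m}}|\widehat\mu(rt)|^2\dd r\leq\frac{2T}{N'}.
\end{align*}
For such a window, \eqref{eq:salem} and \eqref{eq:undo} give $\Lambda/2\leq\frac34T+Y^{-s}U_a(t)$. Since $\Lambda\geq3T$, we get $U_a(t)\geq\Lambda Y^s/4$. Markov's inequality and \eqref{eq:average} now yield
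\begin{align*}
\sigma(\cI\leq T)\leq\frac2{N'}\sum_a\sigma\big(U_a\geq\Lambda Y^s/4\big)\leq Cm\Lambda^{s+\eps}Y^{-s}\leq Cm^2T^{s+\eps}N^{-s}.
\end{align*}
As $T\leq N$ and $m\leq C(\log N)^2$, this proves \eqref{eq:goal}.

\smallskip\textbf{Part (iv)}: We may assume that $n$ is large and that $n^{-1/2}\leq u\leq3$, since the claim is trivial otherwise. Put
\begin{align*}
T\coloneqq6/u,\qquad R\coloneqq\lceil144L^2T\log(3T)\rceil,\qquad N\coloneqq\lfloor n/R\rfloor.
\end{align*}
For large $n$, we have $R\leq n$ and $N\geq n/(2R)$. Call an index $i\in[0,R)$ \emph{good} for the direction $t$ if $\|M_N^{(iN)}\|_2^2>2T$.

We pass from the sequence shifted by $iN$ to the one shifted by $(i+1)N$, using part (i) if $i$ is good and \eqref{eq:trivial} otherwise. If at least $R/2$ indices are good, this gives
\begin{align*}
p_n\leq p_{RN}\leq\frac5T+3\exp\Big(-\frac R{144L^2T}\Big)\leq\frac6T=u.
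\end{align*}
By Markov's inequality and part (iii), applied to each shifted sequence,
\begin{align*}
\sigma(p_n>u)\leq2\max_{i<R}\sigma\big(\|M_N^{(iN)}\|_2^2\leq2T\big)\leq CN^\eps(T/N)^\gamma\leq Cn^\eps\Big(\frac{\log n}{nu^2}\Big)^\gamma.
\end{align*}
Since $\eps$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first reduce to the setting of Section~\ref{sec:general}. Let $V$ be the span of the differences $z_i-z_j$. The space $V+OV+\dots+O^{d-1}V$ is invariant under $O$ by the Cayley--Hamilton theorem, so $K$ lies in one of its translates. By \eqref{eq:span}, this space is $\R^d$.

If $V\neq\R^d$, we replace the system by its $d$-th iterate. The iterate has the same attractor and satisfies \eqref{eq:osc}. Its $L^d$ digits are distinct by \eqref{eq:osc}, and their affine hull is $\R^d$. We then dilate so that the digits lie in $B(0,\frac1{20})$. These operations only affect the constant in \eqref{eq:main_tail}.

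Now take $\cZ=\{z_1,\dots,z_L\}$ and $O_j=O^j$. By \eqref{eq:osc}, the images of $U$ under the $L^n$ compositions of $n$ maps are disjoint. Each contains a ball of radius $cL^{-n}$ within distance $CL^{-n}$ of the corresponding point $x_v$. Comparing volumes gives \eqref{eq:sep} for $a=0$, and the general case follows from $x_v^{(a)}=O^ax_v$.

Parts (ii) and (iv) of Theorem~\ref{thm:general} now prove \eqref{eq:main_tail} for some $\gamma>0$. We can assume $\gamma\leq\frac12$, since \eqref{eq:nc} remains true when $\gamma$ is decreased.

In the two special cases no iteration is needed. Example~\ref{ex:three} gives $\gamma=\frac12$ for three non-collinear digits. Example~\ref{ex:four} gives every $\gamma<\frac14$ for the four-corner set. The endpoint $\gamma=\frac14$ follows by adjusting $\eps$, because \eqref{eq:main_tail} is non-trivial only for $1\leq nu^2\leq Cn$.

For part (ii), the lengths $|\pi_tK_n|$ are uniformly bounded, so integrating \eqref{eq:main_tail} gives
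\begin{align*}
\Fav(K_n)\leq n^{-1/2}+Cn^{\eps-\gamma}\int_{n^{-1/2}}^Cu^{-2\gamma}\dd u\leq Cn^{\eps-\gamma}\log(2n),
\end{align*}
with $\eps>0$ arbitrary.

For part (iii), apply \eqref{eq:main_tail} with $u=n^{-1/2+\eps/2}$ and with $\gamma\eps/2$ in place of $\eps$. The exceptional set of directions has measure at most $Cn^{-\gamma\eps/2}$, which is summable along powers of two. The claim follows from the Borel--Cantelli lemma and the monotonicity of $|\pi_tK_n|$ in $n$.
\end{proof}

\end{document}
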